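\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\fO}{\mathfrak O}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\cov}{cov}

\title{Abelian Semi-regular Relative Difference Sets\\
with Forbidden Subgroups of Non-prime-power Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the forbidden subgroup of an abelian semi-regular relative
difference set need not have prime power order. Let $n$ be an odd integer
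such that $2$ has odd multiplicative order modulo $n$, and let $N$ be any
abelian group of order $n$. We construct a finite abelian group $G$, of
order $m$ say, and an $(m,n,m,m/n)$ relative difference set in $G\times N$
relative to $N$. Equivalently, there is a perfect nonlinear function from
$G$ to $N$. The hypothesis holds whenever all prime divisors of $n$ are
congruent to $7$ modulo $8$, so $n$ may have arbitrarily many distinct
prime divisors.
\end{abstract}

\section{Introduction}

Let $N$ be a subgroup of order $n$ in a group of order $mn$. A $k$-subset
$R$ of that group is an $(m,n,k,\lambda)$ \emph{relative difference set}
(RDS) with \emph{forbidden subgroup} $N$ if the quotients $r_1r_2^{-1}$ of
distinct elements of $R$ avoid $N$ and represent every element outside $N$
exactly $\lambda$ times. It is \emph{abelian} if the ambient group is, and
\emph{semi-regular} if its parameters are $(m,n,m,m/n)$.

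Let $G$ and $N$ be finite abelian groups. A function $F:G\to N$ is
\emph{perfect nonlinear} if its graph is a semi-regular RDS in $G\times N$
relative to $N$. The usual character criterion (see \cite{bjl}) takes the
following form.

\begin{Proposition}\label{char}
A function $F:G\to N$ is perfect nonlinear if and only if
\[
\Big|\sum_{g\in G}\chi(F(g))\psi(g)\Big|^2=|G|
\]
for all non-principal characters $\chi$ of $N$ and all characters $\psi$
of $G$.
\end{Proposition}

Most known semi-regular RDS lie in $p$-groups. Abelian examples with $n>2$
in groups of other orders were found by Davis, Jedwab and Mowbray
\cite{djm}, by Leung, Ling and Ma \cite{llm}, and by Feng \cite{feng}.
Feng and Xiang \cite{fx} studied how large the forbidden subgroup can be in
such groups. They constructed non-abelian $(4q,q,4q,4)$ RDS, and excluded
abelian ones when $q>3$ is prime. Further non-existence results are in
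\cite{lsz}.

In all these constructions, and to our knowledge in every abelian example
in the literature, $n$ is a prime power. It is natural to ask whether this
is necessary. For abelian RDS with $m=n$ it is, by theorems of Ganley
\cite{ganley} and of Blokhuis, Jungnickel and Schmidt \cite{bjs}. For
perfect nonlinear functions it would follow from the conjecture, recorded
in \cite{kido}, that generalized Hadamard matrices exist only over groups
of prime power order. We prove that it is not necessary.

\begin{Theorem}\label{main}
Let $n>1$ be an odd integer such that $2$ has odd multiplicative order
modulo $n$. For every abelian group $N$ of order $n$ there is a finite
abelian group $G$ such that $G\times N$ contains a $(|G|,n,|G|,|G|/n)$ RDS
relative to $N$.
\end{Theorem}

The hypothesis holds if every prime divisor of $n$ is congruent to $7$
modulo $8$, for example if $n=161=7\cdot23$. If $F$ is the corresponding
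perfect nonlinear function, then $(F(gh^{-1}))_{g,h\in G}$ is a generalized
Hadamard matrix over $N$. So the conjecture above fails even for matrices
developed over an abelian group.

The construction first produces a function that has the right character
sums but is allowed to vanish, as is its Fourier transform. Sections 2 and
3 reduce the existence of such a function to three arithmetic conditions,
and Section 4 shows that they can be met. In Section 5 we arrange copies of
the function so that their supports tile a space, and, in a different
grouping, their spectra tile the dual space. Section 6 assembles the RDS.

Several ingredients are classical. We use the Maiorana--McFarland and
partial spread constructions of bent functions \cite{mcf,dillon}, and
Wilson's cyclotomic method \cite{wilson}. The assembly from pieces with
disjoint spectra is modelled on Turyn's product theorem \cite{turyn} and
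the building sets of Davis and Jedwab \cite{dj}. We also use that odd
primes are not self-conjugate modulo large powers of $2$. For the prime
$3$, Schmidt \cite{schmidt} recently used this to construct new Hadamard
difference sets.

We now fix notation and give two preparatory results. From here on, $N$ is
a multiplicative group as in Theorem~\ref{main}, and
\[
\Lambda=\Z[1/2],\qquad \cR=\Q[N]\Big/\Big(\sum_{\nu\in N}\nu\Big).
\]
We regard $N$ as a subset of $\cR$. Spans are taken over $\Lambda$ unless
we say otherwise. A \emph{space} is a finite vector space over $\F_2$. For
a vector-valued function $f$ on a space $B$, and $y$ in the dual space, put
\[
\hat f(y)=|B|^{-1/2}\sum_{x\in B}(-1)^{\langle x,y\rangle}f(x).
\]
The \emph{spectrum} of $f$ is the support of $\hat f$.

A \emph{measure} $\mu$ on a rational vector space is a finitely supported
function with rational values, possibly negative. It is \emph{dyadic} if
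its values lie in $\Lambda$. Its \emph{mass}, \emph{mean} and \emph{second
moment} are $\sum\mu(v)$, $\sum\mu(v)v$ and $\sum\mu(v)\,v\otimes v$. If
$\mu$ has mass $1$ and mean $h$, its covariance $\cov(\mu)$ is its second
moment minus $h\otimes h$.

\begin{Lemma}\label{arr}
Let $S$ be a finite set of vectors, and let $L$ be the span of their
differences. Let $E$ be a finite set partitioned into fibers. For $e\in E$
let $\mu_e$ be a dyadic measure of mass $1$ on $S$, with mean $h(e)$.
Suppose that $\sum_{e\in\phi}\mu_e(s)$ is an integer at least $4$ for each
fiber $\phi$ and each $s\in S$. Let $\Omega$ be the set of functions
$E\to S$ taking each value with that multiplicity on each fiber.

Let $C=(C_{ee'})$ be a symmetric tensor in $L^E\otimes L^E$ such that
$C_{ee}=\cov(\mu_e)$ and $\sum_{e\in\phi}C_{ee'}=0$ for all $\phi,e'$. Then
some dyadic measure of mass $1$ on $\Omega$ has mean $h$ and covariance
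$C$.
\end{Lemma}

\begin{proof}
Start with a point mass on $\Omega$. Adding the difference of two point
masses related by a transposition within a fiber changes the marginals at
two positions by $\pm(\delta_s-\delta_{s'})$. Dyadic combinations of these
changes give a measure with marginals $\mu_e$. Its covariance $C'$ has all
the properties assumed of $C$. So $C-C'$ has zero diagonal and zero sums
along fibers in each index.

Let $e_1,\dots,e_4$ be distinct, with $e_1,e_2$ in one fiber and $e_3,e_4$
in one fiber. Let $d,d'$ be differences of elements of $S$, and put
$x=d(\delta_{e_1}-\delta_{e_2})$ and $x'=d'(\delta_{e_3}-\delta_{e_4})$.
There is $v$ with $v,v+x,v+x',v+x+x'\in\Omega$. The alternating sum of
these four point masses has zero marginals and second moment
$x\otimes x'+x'\otimes x$.

Since $2$ is invertible, it remains to see that $C-C'$ is a combination of
the tensors $x\otimes x'$. For two different fibers this is clear. For a
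single fiber of size $f\ge4$, it says that the $4$-cycles generate the
integral cycle space of $K_{f,f}$ minus a perfect matching. This holds
because every cycle of length at least $8$ has a chord, and the three
vertices on one side of a $6$-cycle have a common neighbour.
\end{proof}

\begin{Theorem}[Gruslys, Leader and Tomon \cite{glt}]\label{glt}
Let $\mathcal F$ be a family of subsets of a finite set $S$, and let $r$ be
a positive integer. Suppose that one multiset of members of $\mathcal F$
covers every point exactly $r$ times, and another covers every point a
positive number of times congruent to $1$ modulo $r$. Then some power $S^t$
can be partitioned into sets each of which is a member of $\mathcal F$ in
one coordinate and a singleton in all the others.
\end{Theorem}

\section{Functions with prescribed values and Fourier values}

In this section $q$ is a power of $4$. The additive group of $\F_q$ acts on
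a finite-dimensional rational vector space $W$ by operators $\tau_x$ with
$\sum_x\tau_x=0$. Thus $W=\bigoplus_{\theta\in\F_q^*}W_\theta$, where
$\tau_x$ acts on $W_\theta$ as $(-1)^{\tr(\theta x)}$. A \emph{domain} is a
set $P=\F_q^k$ with $k$ even. For $f:P\to W$ define
\[
\tilde f(y)=|P|^{-1/2}\sum_{x\in P}\tau_{x\cdot y}f(x).
\]
This transform is an involution. If $b(s)=s_1s_2+s_3s_4+\cdots$ on another
domain, then the transform of $\tau_{b(s)}f(x)$ is
$\tau_{b(s)}\tilde f(x)$. We call this operation \emph{padding}.

Let $[w]$ be the uniform probability measure on the orbit of $w$, and let
$\law(f)$ be the average of the measures $[f(x)]$. Write $\mu\sim\mu'$ if
$\mu=\law(f)$ and $\mu'=\law(\tilde f)$ for some $f$. Write $f\doteq f'$ if
$f(x)$ and $f'(x)$ lie in the same orbit for every $x$.

\begin{Lemma}\label{equiv}
The relation $\sim$ is an equivalence relation on invariant dyadic
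probability measures, and it is preserved by dyadic convex combinations.
\end{Lemma}

\begin{proof}
Symmetry is clear. By padding, finitely many functions may be assumed to
have the same domain. The transform of
$(r,s,x)\mapsto\tau_{r\cdot s}f_r(x)$ is
$(r,s,x)\mapsto\tau_{r\cdot s}\tilde f_s(x)$. This proves the statement
about convex combinations. It also gives reflexivity, since $[w]\sim[w]$.

Say that $g$ \emph{covers} $f$ if $g(x,r)\doteq f(x+h(r))$ for some map
$h$, where $r$ ranges over a domain. Covering is transitive and preserves
laws.

\emph{Step 1. If $f\doteq f'$, then there is $F$ such that $F$ covers
$\tilde f$ and $\tilde F$ covers $\tilde f'$, up to ordering the
variables.}

Write $f'(x)=\tau_{\alpha(x)}f(x)$ on $P=\F_q^k$. We may assume
$\alpha(0)=0$. Let $\fm$ be the maximal ideal of
$\F_q[t_1,\dots,t_k]/(t_1,\dots,t_k)^d$, where $d>|P|$. Identify $P$ with
the linear forms, so that $\fm=P\oplus\fm^2$.

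The elements $1+x$, $0\ne x\in P$, are independent modulo squares in
$1+\fm$. Indeed, a nonempty product of distinct ones has degree less than
$d$. If it were a square, it would contain only monomials with even
exponents. It would then be a square in the polynomial ring, contrary to
unique factorization. Hence there is a homomorphism $\chi:1+\fm\to\F_q$
with $\chi(1+x)=\alpha(x)$ for all $x\in P$.

Extend $f$ by zero to $\fm$, and for $u,w\in1+\fm$ put
\[
M(u,w)=(|\fm|/|P|)^{1/2}\,\tau_{\chi(w)}f(uw-1)
      =(|\fm|/|P|)^{1/2}\,\tau_{\chi(u)}f'(uw-1).
\]
Use the coefficients of $u-1$ and $w-1$ as coordinates. Let $F$ be the
transform of $M$ in $u$ alone. Then $\tilde F$ is the transform of $M$ in
$w$ alone. Substituting $w=u^{-1}(1+x)$ gives
\[
\tilde F(u,\xi)\doteq|P|^{-1/2}\sum_{x\in P}\tau_{\xi\cdot(u^{-1}x)}f'(x)
=\tilde f'\big(\xi_1+h(u,\xi_2)\big)
\]
for some $h$. Here $\xi=\xi_1+\xi_2\in P\oplus\fm^2$, and we used
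$u^{-1}x\equiv x\pmod{\fm^2}$. The same computation applies to $F$.

\emph{Step 2. If $\tilde F$ covers $f$, then there is $F'$ with the same
law as $F$ such that $\tilde F'$ covers $\tilde f$.}

Suppose $\tilde F(x,r)\doteq f(x+h(r))$. Let $s$ range over the same domain
as $r$, and apply Step 1 to
\[
\tau_{b(s)}\tilde F(x,r)\doteq\tau_{r\cdot s}f(x+h(r)).
\]
The transform of the left side has the law of $F$. On the right, summing
first over $s$ shows that the transform covers $\tilde f$.

\emph{Step 3. Transitivity.}
Suppose $\law(\tilde F)=\law(f)$. After padding, the domains agree and
$\tilde F\doteq f\circ\pi$ for a permutation $\pi$. Put
$g(x,y)=\tau_{x\cdot\pi(y)}f(\pi(y))$. After padding $F$ again, $\tilde F$
covers $g$. Also $\tilde g(u,v)\doteq f(u)$, so $\tilde g$ covers $f$. Two
applications of Step 2 give $\law(F)\sim\law(\tilde f)$.
\end{proof}

\begin{Proposition}\label{univ}
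Let $\mu,\mu'$ be invariant dyadic probability measures on $W$. If their
second moments agree and their supports have the same span $L$, then
$\mu\sim\mu'$.
\end{Proposition}

\begin{proof}
Let $\mathcal K$ be the span of all $\law(f)-\law(\tilde f)$ with $f$
taking values in $L$. Let $\langle w\rangle$ be the class of $[w]-[0]$
modulo $\mathcal K$. Take $w,d\in L$, and write $d=\sum d_\theta$ with
$d_\theta\in L\cap W_\theta$. The function on $\F_q^2$ with value $w$ at
$0$, value $d_\theta$ at $(\theta^{-1},0)$, and value $0$ elsewhere has
transform $(w+(-1)^{\tr y_1}d)/q$. The case $d=0$ gives
$\langle w/q\rangle=q^{-2}\langle w\rangle$. Comparing the general case
with the case $w=0$ then gives
\[
\langle w+d\rangle+\langle w-d\rangle
=2\langle w\rangle+\langle d\rangle+\langle-d\rangle .
\]
So the odd part of $\langle\cdot\rangle$ is additive, and its even part
satisfies the parallelogram law and is a quadratic form. Both measures have
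mean $0$, and their second moments agree. Hence $\mu-\mu'\in\mathcal K$. By
Lemma~\ref{equiv} we can write
\begin{equation}\label{cat}
\mu+C\nu'=\mu'+C\nu,
\end{equation}
where $C$ is a power of $2$ and $\nu\sim\nu'$ are supported in $L$.

By Lemma~\ref{equiv}, if a measure dominates a positive dyadic multiple of
$\law(f)$, replacing this part by the same multiple of $\law(\tilde f)$
gives an equivalent measure. Let $L'$ be the union of the supports of the
measures equivalent to $\mu$. By convexity every finite subset of $L'$ lies
in a single such support. So $\tilde f$ takes values in $L'$ whenever $f$
does. Constant functions on $\F_q^2$ show that $0\in L'$ and
$qL'\subseteq L'$. Functions supported on two points show that
$(w+w')/q\in L'$ for $w,w'\in L'$. As $-w=\sum_{x\ne0}\tau_xw$, we get
$L'\supseteq L$. The same holds for $\mu'$. Therefore, for some dyadic
$\delta>0$, each of $\mu,\mu'$ is equivalent to a measure dominating
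$\delta\nu'$.

Put $\mu_t=(1-t)\mu+t\mu'$, and let
$\varepsilon=2^{-i}\le\min(1/2,\delta/4C)$. Let $t<1$ be a nonnegative
multiple of $\varepsilon$. Then $\mu_t-\varepsilon\mu$ dominates $\mu/4$ or
$\mu'/4$, so it can be replaced by a measure $\varepsilon C\nu'+\sigma$
with $\sigma\ge0$. By \eqref{cat},
\[
\mu_t\sim\varepsilon\mu+\varepsilon C\nu'+\sigma
=\varepsilon\mu'+\varepsilon C\nu+\sigma
\sim\varepsilon\mu'+\varepsilon C\nu'+\sigma\sim\mu_{t+\varepsilon}.
\]
Hence $\mu_0\sim\mu_1$.
\end{proof}

\section{A construction of sparse functions with nonzero sum}

Proposition~\ref{univ} gives no control at the principal character of
$\F_q$. The next lemma lets us amplify all other characters while leaving
that one unchanged.

\begin{Lemma}\label{raise}
There are a space $B$ of even dimension and functions
$w:B\to N\cup\{0\}\subset\cR$ and $\beta:B\to\F_2$ with these properties.
The values of $\hat w$ lie in $\pm N\cup\{0\}$, and $\hat w(0)=1$. The
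values of the transform of $(-1)^\beta w$ lie in $\pm2N\cup\{0\}$. The size
of the support of $w$ is a power of $2$.
\end{Lemma}

\begin{proof}
Let $q\ge2n+2$ be a power of $2$. A \emph{plane} in a space is the image of
$\F_q^2$ under an injective $\F_2$-linear map. Its \emph{lines} are the
images of the one-dimensional $\F_q$-subspaces. A \emph{cross} is a union
of two lines of a plane, with $0$ removed. A \emph{star} consists of $n$
disjoint crosses $X_\nu$ $(\nu\in N)$ in one plane, and the points of
$X_\nu$ have \emph{colour} $\nu$. A star has $p=2n(q-1)$ points.

We will find, in some space $Z$, a line $\ell_0$ of colour $1$ and $k$
stars, all pairwise disjoint, such that:
\begin{itemize}
\item[(a)] $\ell_0$ and suitable translates of the $kn$ crosses cover each
point either not at all, or exactly twice and with the same colour;
\item[(b)] $q+kp$ is a power of $2$.
\end{itemize}

Take stars $\Pi,\Pi'$ in planes $E,E'$, and a point $y_0\in\Pi'$ of colour
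$1$. For $x\in\Pi$ and $y\in\Pi'$, give the point
\[
\phi(x,y)=\big(x,\ y-y_0,\ x\otimes(y-y_0)\big)
\in E\oplus E'\oplus(E\otimes_{\F_2}E')
\]
the product of the colours of $x$ and $y$. The rows $\phi(\Pi,y)$ and
columns $\phi(x,\Pi')$ of this grid are translates of stars, obtained from
the linear maps
\[
x\mapsto(x,0,x\otimes(y-y_0)),\qquad y\mapsto(0,y,x\otimes y).
\]
These $2p$ stars are pairwise disjoint, and their translates cover the grid
twice.

The row $y=y_0$ is $\Pi$ itself. Omit it. Suppose $E$ lies in a space
$Z_0$, and regard $E'\oplus(E\otimes E')$ as new coordinates. The remaining
$2p-1$ stars avoid $Z_0$. Translate each subgrid $\phi(X_\nu,\Pi')$,
together with the crosses covering it, by an arbitrary $t_\nu\in Z_0$.
Outside $Z_0$ the subgrids stay disjoint, since there the new coordinates
determine $(x,y)$, and they are covered twice. Inside $Z_0$ we obtain each
set $X_\nu+t_\nu$ once, with colour $\nu$. We say that these $2p-1$ stars
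\emph{simulate} the translates $X_\nu+t_\nu$. Different simulations will
use different new coordinates.

In $E=\F_q^2$ let $\ell_0$ be the line $x=0$. Together with the affine
lines $y=a^2x+a$ $(a\in\F_q)$, it covers every point zero times or twice.
Divide these $q$ affine lines into pairs. The symmetric difference of each
pair is a translate of a cross, and $\ell_0$ and these $q/2$ translates
still cover every point zero times or twice. Divide the $q/2$ crosses into
pairs. Complete the two crosses in each pair to two stars in which they
have colour $1$, using the same crosses for the other colours. Simulate all
these stars, with the crosses of colour $1$ placed as just described. Move
the other crosses of each pair of stars to a separate coset of $E$ in
$Z_0$. This achieves (a), with an even number $k=(q/2)(2p-1)$ of stars.

We can add $2(2p-1)$ stars by simulating one star twice in a new coset, or
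$2p$ stars by using a whole grid in new coordinates. So $k$ can be any
large even number. There are arbitrarily large powers of $2$ congruent to
$q$ modulo $2p=4n(q-1)$, and (b) follows.

Index $\ell_0$ and the stars by distinct elements of a space $C$. Enlarge
$C$ or $Z$ so that $|Z|=q^2|C|$, and put $B=C\times Z^*$. At an unused
index $c$ let $w(c,\cdot)=0$. At the index of $\ell_0$ let
$w(c,\cdot)=1_{\ell_0^\perp}$ and $\beta=0$. Suppose $c$ indexes a star
whose cross $X_\nu$ has lines $\ell_\nu,\ell'_\nu$ and is translated by
$t_\nu$ in (a). Put
\[
w(c,u)=\sum_\nu\nu\big(1_{\ell_\nu^\perp}+1_{\ell_\nu'^\perp}\big)(u),
\qquad
w'(c,u)=\sum_\nu\nu(-1)^{\langle t_\nu,u\rangle}
\big(1_{\ell_\nu^\perp}-1_{\ell_\nu'^\perp}\big)(u).
\]
Any two of these annihilators meet in the annihilator of the plane, where
both sums vanish. So $w$ takes values in $N\cup\{0\}$, and
$w'=(-1)^\beta w$ for a suitable $\beta$.

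Now $1_{\ell^\perp}(u)=q^{-1}\sum_{v\in\ell}(-1)^{\langle v,u\rangle}$.
Hence $\hat w(\xi,v)$ is a signed sum of the colours with which $\ell_0$
and the stars cover $v$. The transform of $(-1)^\beta w$ is the analogous
sum for $\ell_0$ and the translated crosses. The assertions about values
follow from disjointness and (a). The spectrum of $w$ has size $|C|(q+kp)$,
and by Parseval's identity so has its support.
\end{proof}

\begin{Proposition}\label{sparse}
Let $S$ and $S'=-S'$ be finite $N$-invariant subsets of an $\cR$-module
$V$, all of whose elements have the same nonzero length in some Euclidean
norm. Suppose that:
\begin{itemize}
\item[(i)] $S$ and $S'$ have the same span $L$;
\item[(ii)] there are $N$-invariant probability measures $\mu_0,\mu'_0$
with supports $S,S'$ and equal second moments;
\item[(iii)] there are dyadic measures $a$ on $S$ and $a'$ on $S'$, of mass
$1$ and with equal second moments, such that the mean $h$ of $a$ lies in
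$S'$.
\end{itemize}
Then there are a space $B$ and a function $K:B\to S\cup\{0\}$ such that
$\hat K$ takes values in $S'\cup\{0\}$ and $\hat K(0)\ne0$. Its support and
spectrum have the same size, which is a power of $2$.
\end{Proposition}

\begin{proof}
Let $Q$ be a large power of $2$ such that $(Q-2)\mu_0$ and $(Q-2)\mu_0'$
are dyadic. Put
\[
q=4Q^2,\qquad A=2Qa+Q(Q-2)\mu_0,\qquad A'=2Qa'+Q(Q-2)\mu_0'-\delta_h .
\]
The values of $A$ on $S$ and of $A'$ on $S'$ are large positive integers.
Let $\Omega$ be the set of functions $v:\F_q\to S\cup\{0\}$ taking each
$s\in S$ exactly $A(s)$ times. As $\mu_0$ has mean $0$, every $v\in\Omega$
has $\hat v(0)=h$. By Parseval's identity,
$\sum_{\theta\ne0}\hat v(\theta)\otimes\hat v(\theta)$ is the second moment
of $A'$.

Consider the following linear conditions on a measure $\mu$ on $\Omega$ and
measures $b_\theta$ $(\theta\in\F_q^*)$ on $S'$. The mass of $\mu$ is $1$,
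and $\sum b_\theta=A'$. Under $\mu$ the vector
$(\hat v(\theta))_{\theta\ne0}$ has mean $0$, and its second moment is
block diagonal, with the second moment of $b_\theta$ as block $\theta$.

The uniform measure on $\Omega$, with $b_\theta=A'/(q-1)$, is a solution.
There is also a dyadic solution: choose any dyadic $b_\theta$ with sum
$A'$, and apply Lemma~\ref{arr} to $S\cup\{0\}$, with one fiber and equal
marginals. So the dyadic solutions are dense among all solutions. Choose
one close to the uniform solution. Then all its weights are positive, and
each $b_\theta$ has mass less than $1$.

Let $W=\bigoplus_{\theta\ne0}V$, with $\tau_x$ acting on the summand
$\theta$ by $(-1)^{\tr(\theta x)}$. Average $\mu$ over translations and map
it to $W$ by $v\mapsto(\hat v(\theta))_{\theta\ne0}$. Symmetrize each
$b_\theta$ under sign change, put its missing mass at $0$, and take the
product of these measures. We now have two invariant dyadic probability
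measures on $W$ with equal second moments. Both supports span
$\bigoplus_{\theta\ne0}L$. For the first, this is because transpositions in
$\Omega$ generate all $L$-valued functions with sum zero.

Proposition~\ref{univ} gives a function from some $P=\F_q^{2j}$ to
$\Omega$. View it as $F:\F_q\times P\to S\cup\{0\}$. On the summand
$\theta$, the transform of Section 2 is the ordinary transform with the
characters of $P$ reindexed. Hence
\[
\hat F(\theta,y)\in S'\cup\{0\}\quad(\theta\ne0),\qquad
\hat F(0,y)=q^jh\,\delta_0(y).
\]
By padding we may assume $q^j=2^{Iq/2}$ for an integer $I$. With $w,\beta$
from Lemma~\ref{raise}, introduce variables $t_{e,i}$ for $e\in\F_q$ and
$1\le i\le I$, and put
\[
K_0(x,z,t)=F\Big(x+\sum_{e,i}\beta(t_{e,i})e,\ z\Big)
\prod_{e,i}w(t_{e,i}).
\]
Its transform is $\hat F(\theta,y)$ times the product of the transforms of
the functions $(-1)^{\tr(\theta e)\beta}w$. If $\theta\ne0$, exactly $Iq/2$
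of the factors have $\tr(\theta e)=1$. If $\theta=0$, none does. Thus
$\hat K_0$ takes values in $q^jS'\cup\{0\}$, and $\hat K_0(0)=q^jh$.

Let $K=K_0\otimes\delta_0$, where the last factor is a function on a space
of order $q^{2j}$. This removes the factor $q^j$. The support of $F$ has
size $Q^2|P|$, so the size of the support of $K$ is a power of $2$. By
Parseval's identity its spectrum has the same size.
\end{proof}

\section{A construction of group ring elements of constant modulus}

We now produce sets satisfying the hypotheses of Proposition~\ref{sparse}.
We identify functions on a group, and subsets of it, with group ring
elements. The involution $*$ inverts all group elements, including those of
$N$.

\begin{Lemma}\label{bands}
There are an abelian group $U$ with $2|U|=\lambda^2$ for an integer
$\lambda>0$, a partition $\hat U=\mathcal B_0\cup\mathcal B_1$, and an
$(N\times U)$-invariant probability measure $\sigma$ on $\cR[U]$, with
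support $S_0$, such that
\[
\sum_s\sigma(s)\,ss^*=\lambda^2 .
\]
Moreover every $s\in S_0$ is a sum $s^0+s^1$, where $s^j$ is an $N$-valued
function on $U$ annihilated by all characters of $U$ outside
$\mathcal B_j$.
\end{Lemma}

\begin{proof}
Let $u=4n^2$, $z=u-1$ and $U=\Z_u^k\times\Z_{2u}^z$, with $k$ large. Then
$2|U|$ is a square. For a set $I$ of coordinates, let $\mathcal C_I$ be the
set of characters that are non-principal on exactly those coordinates.

Some union of these classes has size $|U|/2$. Indeed, the nonempty subsets
of the first $k$ coordinates give $\binom ki$ classes of size $z^i$ for
each $i\ge1$. If $k\ge z$, their unions have as sizes all multiples of $z$
up to $u^k-1$. Each of the last $z$ coordinates gives a class of size
$2z+1$. Every other class has size at most $z^k(2u)^z<u^k/4$, and together
they have size more than $|U|/2$. Choose classes of this third kind until
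the size falls short of $|U|/2$ by between $u^k/4$ and $u^k/2$. Use the
second kind to make the shortfall divisible by $z$, and the first kind to
remove it. Call this union $\mathcal B_0$ and its complement
$\mathcal B_1$.

For each $I$ consider the random function $\nu\prod_{i\in I}\phi_i(x_i)$.
Here $\nu$ is uniform in $N$, each $\phi_i$ is uniform among the functions
taking all values of $N$ equally often, and the choices are independent.
For non-principal $\chi\in\hat N$, the character value of this function at
$(\chi,\psi)$ vanishes unless $\psi\in\mathcal C_I$. In that case its mean
square modulus is $|U|^2/|\mathcal C_I|$, by symmetry and Parseval's
identity. To obtain $s^j$, first choose
$\mathcal C_I\subseteq\mathcal B_j$ with probability
$2|\mathcal C_I|/|U|$. Let $\sigma$ be the distribution of $s^0+s^1$, with
independent summands.
\end{proof}

Put $\cA=\cR[U]$. This is a product of non-real cyclotomic fields, and $*$
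is complex conjugation on each. Call $\gamma$ \emph{unitary} if
$\gamma\gamma^*=1$. Let $\fO$ be the image of $\Lambda[N\times U]$ in
$\cA$, and let $L_0$ be the span of the differences of elements of $S_0$.
Then $L_0$ is an ideal of $\fO$. It contains $ns=\sum_\nu(s-\nu s)$ for
$s\in S_0$, so by Lemma~\ref{bands} it contains a nonzero integer.

Below, $\rho$ is a squarefree odd integer. We require it to be divisible by
finitely many primes that depend only on the data chosen so far, including
the odd primes dividing $\lambda$ or $[\fO:L_0]$. Let $\lambda_0$ be the
odd part of $\lambda$. For large $j$, let $A$ be the abelian group of order
$(\rho^j/\lambda_0)^2$ with elementary abelian Sylow subgroups. Put
$\kappa=\lambda\sqrt{|A|}$, which is $\rho^j$ times a power of $2$.

\begin{Lemma}\label{span}
If $\rho$ is divisible by enough primes, there is a root of unity $\zeta$
of $2$-power order such that, for infinitely many $j$, the module
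$L_0\otimes\Lambda[\zeta]$ is spanned by its elements $t$ with
$tt^*=\rho^{2j}$. Here $\zeta^*=\zeta^{-1}$.
\end{Lemma}

\begin{proof}
Let $r$ be squarefree and odd, and let $\zeta$ have order $2^k>r+1$. No
prime divisor of $r$ has a power congruent to $-1$ modulo $2^k$. So
$(r)=\mathfrak a\bar{\mathfrak a}$ with coprime factors in $\Z[\zeta]$. If
$\mathfrak a^h=(\pi)$, then $\alpha=r^h\pi/\bar\pi$ is integral, is coprime
to $\bar\alpha$, and satisfies $\alpha\bar\alpha=r^{2h}$.

Choose a squarefree odd $D>1$ with a power in $L_0$, and let
$\zeta_0,\alpha,h$ be as above for $D$. The $D$-adic completion of
$\Z[\zeta_0]$ is a product of two factors interchanged by conjugation, with
$\alpha$ a unit in the first. The completion of
$L_0\otimes\Lambda[\zeta_0]$ splits accordingly as $L_+\times L_-$.

Choose finitely many generators $d$ of $L_0$ that are invertible in $\cA$.
Let $i$ be a large multiple of $h$. For $x=(D^{-i}d,1)$ we have
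\[
D^ix/x^*=(d,\ D^{2i}/d^*)\in L_+\times L_- .
\]
Approximating $x$ by an element of $\cA\otimes\Q(\zeta_0)$, we obtain $t_d$
in that algebra with $t_dt_d^*=D^{2i}$ and $t_d\in(d+DL_+)\times L_-$.

Suppose $\rho=Dr$, where $r$ is divisible by all other odd primes in the
denominators of the $t_d$. Choose $\zeta,\beta,h'$ for $r$ as in the first
paragraph, with $\zeta_0\in\Z[\zeta]$. Let $j$ be a large multiple of
$hh'$, and let $M$ be the span of the elements in the statement. It is a
module over $\fO\otimes\Lambda[\zeta]$, and it is stable under the
automorphism that inverts $\zeta$ and fixes $\cA$. It contains
$D^j\beta^{j/h'}$ and $D^j\bar\beta^{j/h'}$, hence $D^j$. So
$(L_0\otimes\Lambda[\zeta])/M$ is killed by $D^j$ and splits into two
parts. The elements $r^j\alpha^{(j-i)/h}t_d$ lie in $M$, so the first part
vanishes by Nakayama's lemma. The second vanishes by symmetry.
\end{proof}

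Let $\mathcal Z$ be the set of symmetric tensors in $\cA\otimes\cA$ killed
by $x\otimes y\mapsto xy^*$. For $x\in L_0[A]$ put
$\Delta(x)=(x(a)\otimes x(a))_{a\in A}$.

\begin{Lemma}\label{transport}
There is an odd integer $c_0$ with the following property. Suppose every
prime divisor of $c_0$ divides $\rho$, and $j$ is large. Let
$(D_a)_{a\in A}$ be symmetric tensors in $c_0\rho\,(L_0\otimes L_0)$ with
$\sum_aD_a\in\mathcal Z$. Then $(D_a)$ lies in the span of the differences
$\Delta(x)-\Delta(x')$, where $x,x'\in L_0[A]$ and
$xx^*=x'x'^*=\rho^{2j}$.
\end{Lemma}

\begin{proof}
Use the characters $\psi$ of $\cA$ as coordinates. The unitary element
$x/x^*$ has coordinates $\psi(x)/\bar\psi(x)$. Distinct Laurent monomials
in the coordinates of $x$ are linearly independent. So the unitary elements
span $\cA$ over $\Q$, and the differences of their tensor squares span
$\mathcal Z$ over $\Q$. Clear the denominators of finitely many of them. We
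get a finite set $\Gamma\subset L_0$ with the same two spanning properties,
such that $\pi\pi^*=c_1^2$ for all $\pi\in\Gamma$, where $c_1$ is an odd
multiple of $\lambda_0$.

Let $\Sigma$ be the span of the tensors $\pi\otimes\pi'+\pi'\otimes\pi$,
and $\Sigma_0$ the span of the tensors $\pi'\otimes\pi'-\pi\otimes\pi$, for
$\pi,\pi'\in\Gamma$. Choose an odd multiple $c_0$ of $c_1$ such that the
symmetric tensors in $c_0(L_0\otimes L_0)$ lie in $\Sigma$, and those that
belong to $\mathcal Z$ lie in $\Sigma_0$.

Put $q=\rho^j/c_1$. Let $a,a'\in A$ be independent elements of the same
prime order $p$. There are subgroups $H\ni a'$ and $H'\ni a$ of order $q$
with $H\cap H'=1$. Applying characters of $A$, we see that
\[
x_{a,a'}=q\pi+(\pi'a-\pi)H+(\pi a'-\pi)H'
\]
satisfies $xx^*=\rho^{2j}$. This remains true if $a$ or $a'$ is replaced by
$1$, with the same $H,H'$. Also
\[
\Delta(x_{a,a'})-\Delta(x_{a,1})-\Delta(x_{1,a'})+\Delta(x_{1,1})
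=(\pi\otimes\pi'+\pi'\otimes\pi)(1-a)(1-a').
\]
The ideal generated by such products $(1-a)(1-a')$ contains
\[
(1-a)(1-aa')-a(1-a)(1-a')=(1-a)^2,
\]
and hence $p(1-a)$. Since the span in the statement is invariant under $A$,
it contains every family with entries in $\rho\Sigma$ and sum zero.

Next, $x=q\pi+(\pi'-\pi)H-(\pi'+\pi)H'$ also satisfies $xx^*=\rho^{2j}$.
The families $\Delta(x)-\Delta(q\pi)$ and $\Delta(q\pi')-\Delta(q\pi)$ have
entries in $\Sigma$. Their sums are $2q-2$ and $q^2$ times
$\pi'\otimes\pi'-\pi\otimes\pi$, and these two integers are coprime. So
every element of $\rho\Sigma_0$ is the sum of a family in our span with
entries in $\rho\Sigma$. The lemma follows.
\end{proof}

The next lemma is the only place where the hypothesis on the order of $2$
is used.

\begin{Lemma}\label{seed}
Let $s_0\in S_0$ and let $c$ be a power of $\rho$. For all large $j$ there
is $h_0\in\cA[A]$ with $h_0h_0^*=\kappa^2$, all of whose coefficients lie
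in $s_0+cL_0$.
\end{Lemma}

\begin{proof}
By enlarging $c$, we may replace $cL_0$ with $c\fO$. For $1<d\mid n$, no
power of $2$ is congruent to $-1$ modulo $d$. So a prime above $2$ in the
$d$th cyclotomic field is not fixed by conjugation. If $\pi$ generates a
power of that prime, then $\pi/\bar\pi$ is a unitary element of infinite
order and a unit away from $2$. Make such a choice in each component of
$\cR$, and take a suitable power. This gives a unitary
$\upsilon\in1+\rho\fO$ none of whose components is $1$.

The $\rho$-adic logarithm $\log\upsilon$ is therefore invertible in the
completion of $\cA$. If $M$ divides a power of $\rho$, then
$y_M=(\upsilon^M-1)/M$ lies in $\fO$, and $y_M\to\log\upsilon$ as $M\to0$
$\rho$-adically. Choose a power $c_2$ of $\rho$ such that
$-c_2s_0/(\lambda\log\upsilon)$ lies in the completion of $\fO$.
Approximate this element by a finite sum $\sum_i\gamma_i$ with
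$\gamma_i\in\pm(N\times U)$. Then, for all sufficiently divisible $M$,
\begin{equation}\label{approx}
-\frac{\lambda y_M}{c_2}\sum_i\gamma_i\in s_0+c\fO .
\end{equation}

Fix a large power $q$ of $\rho$, divisible by $cc_2$. For large $j$ write
$A=A_0\times A_1$ with $|A_0|=q^2$. Using a spread in each Sylow subgroup
of $A_0$, choose subgroups $H_i$ of order $q$ with pairwise trivial
intersections. The elements $f_i=H_i/q-A_0/q^2$ are orthogonal idempotents.
Put $M=\sqrt{|A|}/c_2$ and
\[
h_0=\kappa\Big(1+\sum_i(\gamma_i-1)f_i\Big)
   +\kappa(\upsilon^M-1)\frac{A_1}{|A_1|}\sum_i\gamma_if_i .
\]
Each character of $A$ sends $h_0/\kappa$ to $1$, $\gamma_i$ or
$\upsilon^M\gamma_i$, so $h_0h_0^*=\kappa^2$. For large $j$ the first term
has coefficients in $c\fO$. The coefficient of the second term at
$(a_0,a_1)$ is
\[
\frac{\lambda y_M}{c_2}\sum_i\gamma_i\big(q\,1_{H_i}(a_0)-1\big),
\]
and this lies in $s_0+c\fO$ by \eqref{approx}.
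\end{proof}

\begin{Proposition}\label{data}
There are a finite abelian group $E$ and subsets $S,S'$ of $V=\cA[E]$
satisfying the hypotheses of Proposition~\ref{sparse}, such that every
element of $S$ has all its coefficients in $S_0$, and $uu^*=2|U||E|$ for
every $u\in S'$.
\end{Proposition}

\begin{proof}
\emph{Choice of parameters.}
Fix $s_0\in S_0$. The measures $\delta_{\nu s}-\delta_s$, with $\nu\in N$
and $s\in S_0$, have means spanning $\cA$ over $\Q$. Choose a linear map
$\Phi$ from $\cA$ to their rational span such that $\Phi(x)$ has mean $x$.
Each $\Phi(x)$ has mass $0$ and satisfies $\sum_s\Phi(x)(s)\,ss^*=0$. The
measure $\eta=\sigma-\delta_{s_0}+\Phi(s_0)$ has mass $0$ and mean $0$.

Choose $\rho$ divisible by the primes required above and by the odd primes
in the denominators of $\eta$ and $\Phi(L_0)$. Choose a power $c$ of
$\rho$, divisible by $c_0\rho$, such that $c\eta$ and the measures in
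$c\,\Phi(L_0)$ have values in $c_0\rho\Lambda$. Let $2^k$ be the order of
$\zeta$ in Lemma~\ref{span}. Choose $j$ so that
Lemmas~\ref{span}--\ref{seed} apply, $c$ divides $|A|$, and
$\kappa\in cL_0$. Choose numbers $t_a\in c\Lambda$ $(a\in A)$, very close
to $1$, with $\sum t_a=|A|$. Finally, let $J$ be large, with
$(2^J-1)\fO\subseteq cL_0$.

Put $Y=\Z_{2^J}^2$, $X=2^kY$ and $E=A\times Y$. The fibers of $E$ are the
cosets of $X$. Write $e_X=X/|X|$ and $e_Y=Y/|Y|$, and set
\[
h=2^J\big(h_0e_Y+\kappa(1-e_Y)\big).
\]
Then $hh^*=\lambda^2|E|$, and all coefficients of $h$ lie in $s_0+cL_0$.
The averages of $h$ over the fibers are $2^{-J}$ times vectors independent
of $J$. For $e=(a,y)\in E$ define
\[
\mu_e=\delta_{s_0}+\Phi(h(e)-s_0)+t_a\eta .
\]
This is a dyadic measure of mass $1$ and mean $h(e)$. Computing moments
about $s_0$ shows that $\cov(\mu_e)\in c_0\rho\,(L_0\otimes L_0)$. By
Lemma~\ref{bands} and the choice of the $t_a$,
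\begin{equation}\label{energy}
\sum_{e,s}\mu_e(s)\,ss^*=\lambda^2|E|=\sum_eh(e)h(e)^* .
\end{equation}
Hence $\sum_e\cov(\mu_e)\in\mathcal Z$.

The average of $\mu_e$ over a fiber is close to $\sigma$, and it is dyadic
with denominator $O(2^J)$. A fiber has $4^{J-k}$ points. So the sums of the
$\mu_e$ over fibers have large positive integer values. Let
$\Omega\subset S_0^E$ be as in Lemma~\ref{arr}, and let $S$ be the union of
the translates of $\Omega$ under $N\times U\times E$.

\emph{Condition (i).}
Let $L^\circ$ be the module of $L_0$-valued functions on $E$ with sum zero
on each fiber. It is spanned by the differences of elements of $\Omega$,
and $v-h\in L^\circ$ for $v\in\Omega$. We have
\[
L^\circ=\bigoplus_\epsilon L_\epsilon,\qquad
L_\epsilon=\epsilon L_0[E],
\]
where $\epsilon$ runs over the primitive idempotents of $\Q[Y]$ orthogonal
to $e_X$. These correspond to the characters of order greater than $2^k$.
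Call $u_\epsilon\in L_\epsilon$ \emph{flat} if
$u_\epsilon u_\epsilon^*=\lambda^2|E|\epsilon$. By Lemma~\ref{span}, the
flat elements span $L_\epsilon$.

Let $\mathcal U$ be the set of sums $\sum_\epsilon u_\epsilon$ with all
components flat. Each $x\in he_X+\mathcal U$ satisfies
$xx^*=\lambda^2|E|$, and $h$ is such an element. Take a finite subset
$\mathcal U_0=-\mathcal U_0$ of $\mathcal U$ that spans $L^\circ$ and
contains $h-he_X$ and the finitely many elements used for (iii) below. Let
$S'$ be the union of the translates of $\pm(he_X+\mathcal U_0)$ under
$N\times U\times E$. Both $S$ and $S'$ span $L^\circ+\fO[E]he_X$. By
\eqref{energy}, their elements all have the same length.

\emph{Condition (ii).}
For a measure invariant under $N\times U\times E$, the second moment is
determined by the average of $vv^*$. Take the uniform measure on $S'$. On
$S$, take the average of the translates of the uniform measure on $\Omega$.
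For $v\in\Omega$ put $v^\circ=v(1-e_X)$, so that
$vv^*=\lambda^2|E|e_X+v^\circ v^{\circ*}$. Under the uniform measure,
different fibers are independent and the positions within a fiber are
exchangeable. So the average of $v^\circ v^{\circ*}$ is $\gamma(1-e_X)$ for
some $\gamma\in\cA$. Comparing coefficients of the identity, and using
\eqref{energy}, gives $\gamma=\lambda^2|E|$. Thus the average of $vv^*$ is
$\lambda^2|E|$, as it is on $S'$.

\emph{Condition (iii).}
Let $\mathcal C$ be the span of the tensors $u\otimes u-u'\otimes u'$ with
$u,u'\in\mathcal U$. We claim that some $C\in\mathcal C$ has
$C_{ee}=\cov(\mu_e)$ for all $e$. Changing the signs of components shows
that $\mathcal C$ contains
\begin{itemize}
\item[(1)] $u_\epsilon\otimes u_\epsilon-u'_\epsilon\otimes u'_\epsilon$
for flat $u_\epsilon,u'_\epsilon$;
\item[(2)] $x\otimes x'+x'\otimes x$ for $x\in L_\epsilon$ and
$x'\in L_{\epsilon'}$, where $\epsilon\ne\epsilon'$.
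\end{itemize}
For (2) we also used that the flat elements span.

If $x$ is as in Lemma~\ref{transport}, then a suitable power of $2$ times
$x\epsilon$ is flat. Summing the diagonal of its tensor square over $Y$
gives a fixed power of $2$ times $\Delta(x)$. So by that lemma, tensors of
type (1) match the sums $\sum_y\cov(\mu_{(a,y)})$ for all $a$.

What remains is a family of symmetric tensors in $L_0\otimes L_0$ with sum
zero over $Y$ for each $a$. Tensors of type (2) match it, provided that the
pointwise products of functions in $\epsilon\Lambda[Y]$ and
$\epsilon'\Lambda[Y]$, for $\epsilon\ne\epsilon'$, span all
$\Lambda$-valued functions on $Y$ with sum zero. We may check this after
adjoining the $2^J$th roots of unity to $\Lambda$. Given a non-principal
character $\omega$ of $Y$, choose $\theta$ of order $2^J$ with
$\langle\theta\rangle\cap\langle\omega\rangle=1$. Then $\theta$ and
$\omega\theta^{-1}$ generate different subgroups of order $2^J$, and their
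product is $\omega$. This proves the claim.

Lemma~\ref{arr} now gives a dyadic measure $a$ of mass $1$ on $\Omega$,
with mean $h$ and second moment $h\otimes h+C$. For $a'$, take $\delta_h$
plus the combination of differences of the measures
$\frac12(\delta_{he_X+u}+\delta_{he_X-u})$ that corresponds to $C$.
\end{proof}

\section{Tilings by supports and by spectra}

\begin{Proposition}\label{tiling}
Let $S,S'$ satisfy the hypotheses of Proposition~\ref{sparse}. There are a
space $T$, an integer $k\ge1$, and a finite family of functions
$W_\alpha:T\to S\cup\{0\}$, with labels
$\mathbf i(\alpha),\mathbf j(\alpha)\in\F_2^k$, such that:
\begin{itemize}
\item each $\hat W_\alpha$ takes values in $S'\cup\{0\}$;
\item for each $z\in\F_2^k$, the supports of the $W_\alpha$ with
$\mathbf i(\alpha)=z$ partition $T$;
\item for each $z\in\F_2^k$, the spectra of the $W_\alpha$ with
$\mathbf j(\alpha)=z$ partition the dual of $T$.
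\end{itemize}
\end{Proposition}

\begin{proof}
Translating a function changes its transform only by signs. So supports may
be moved by affine maps, while spectra may be moved only by linear maps.

Let $q>1$ be a power of $2$ with $q\equiv1\pmod n$. Choose distinct
$a_\nu\in\F_q$ for $\nu\in N$, and put
\[
\ell_\nu=\{(x,a_\nu x):x\in\F_q\},\qquad \ell=\ell_1,\qquad
\omega=\sum_\nu\nu\,1_{\ell_\nu}.
\]
The function $\omega$ is $N$-valued on its support
$\Pi=\bigcup\ell_\nu\setminus\{0\}$. Under the pairing $\tr(xy'+x'y)$, both
$\omega$ and $1_\ell$ equal their transforms. A \emph{copy} of a subset of
a space is its image under an injective $\F_2$-linear map of that space.
Call a set \emph{tileable} if it is a disjoint union of copies of $\Pi$.

Let $K$ be the function on $B$ from Proposition~\ref{sparse}, with support
$P$ and spectrum $P^*\ni0$. Identify $B$ with its dual, and translate so
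that $0\in P$. Tensoring $K$ with the indicator of a subspace of order
$2^b$ in $\F_2^{2b}$ multiplies $|B|/|P|$ by $2^b$. As $|\Pi|$ is odd, we
may assume that $|\Pi|$ divides $|B|-|P|$ and that $|B|\ge2q$.

\emph{Step 1. Some tileable sets.}
Let $Q=q^d$, with $d$ a large multiple of $n$. Then $\F_q^*$ consists of
$n$th powers in $\F_Q$. By Weil's bound \cite[Theorem 5.41]{ln}, the number
of $\xi\in\F_Q$ for which the $n$ elements $\xi+a_\nu$ lie in prescribed
cosets of the $n$th powers is $Q/n^n+O_n(\sqrt Q)$. Choose $\xi\notin\F_q$
for which these cosets are distinct. The maps
$(x,y)\mapsto\eta(x\xi+y)$, with $\eta$ running over the $n$th powers
modulo $\F_q^*$, show that $\F_Q^*$ is tileable. Hence so is the set of
nonzero vectors in any $\F_Q$-space.

If $\Sigma$ is tileable and $Z$ is a space with $|Z|\ge q$, then
$Z\times\Sigma$ and $(Z\setminus\{0\})\times\Sigma$ are tileable. To see
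this, make $Z$ a field and choose an additive injection
$\iota:\F_q\to Z$. Over each copy of $\Pi$, use the maps
$(x,y)\mapsto(a\iota(x),x,y)$, with $a\in Z$ or $a\in Z\setminus\{0\}$.

\emph{Step 2. The complement of $P\times\ell$.}
Choose a tileable set $\{d_e:e\in B\setminus P\}$ of distinct vectors in
some $\F_2^r$. Put $D=\F_Q^r$ and $M_0=B\times\ell\times D$. The lines
$D_e=\F_Qd_e$ are distinct. The complement of $P\times\ell\times0$ in $M_0$
is the disjoint union of the following sets:
\begin{itemize}
\item $(\{0,e\}\times\ell\times D_e)\setminus
(0\times\ell\times\{0,d_e\})$, for each $e\in B\setminus P$;
\item $(B\setminus\{0,e\})\times\ell\times(D_e\setminus\{0\})$, for each
$e\in B\setminus P$;
\item $0\times\ell\times\{d_e:e\in B\setminus P\}$;
\item $B\times\ell\times(D'\setminus\{0\})$, for every other $\F_Q$-line
$D'$ of $D$.
\end{itemize}
Each is tileable by Step 1. For the first, note that it is the complement
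of a subspace of order $2q$ and index $Q$. The same argument applies to
$P^*$, with the same $M_0$.

\emph{Step 3. Tiling a whole space.}
Let $|P|=2^b$. Every nonzero ideal of $\F_2[B]$ contains the sum of all
group elements. So $B-Pf\equiv0\pmod2$ for some $f\in\Z[B]$. Expand the
$(b+1)$st tensor power of $B-Pf$. It shows that the constant function $1$
on $B^{b+1}$ is congruent modulo $2^b$ to a combination of translates of
$P$ placed in single coordinates. The coefficients can be taken positive.
Also, all translates in the first coordinate cover each point exactly $2^b$
times. By Theorem~\ref{glt}, some space $H$ is partitioned into sets
$a+\iota(P)$, with each $\iota:B\to H$ injective and linear. The same holds
for $P^*$. By enlarging $H$, we may use one $\F_Q$-space for both.

Put $H'=H^{q-1}$, with coordinates indexed by $\theta\in\F_q^*$, and
$M=M_0\times H'$. By Step 1, $P^*\times\ell\times H'$ splits into one copy
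of $P^*\times\ell$ and copies of $P^*\times\Pi$. By Step 2, the rest of $M$
is a disjoint union of copies of $\Pi\times H'$.

Each of these also splits into copies of $P^*\times\Pi$. Indeed, for each
tile $a+\iota(P^*)$ of $H$, and each $z\in H'$ with $\sum z_\theta=0$, use
the injective $\F_2$-linear map
\[
(p,x,y)\mapsto\Big(x,y,\ \big(\iota(p)+(x/\theta)a
+x(x+\theta)z_\theta\big)_{\theta\in\F_q^*}\Big).
\]
For fixed $x\ne0$, the coordinate $\theta=x$ determines the tile and
$p\in P^*$ uniquely. The other coordinates then determine $z$ uniquely.

Thus $M$ is partitioned into one copy of $P^*\times\ell$ and copies of
$P^*\times\Pi$. For $P$ we allow translations, and simply tile $H'$ in its
first coordinate. This partitions $M$ into one copy of $P\times\ell$ and
translates of copies of $P\times\Pi$. Two of these tiles differ by a vector
outside the corresponding image of $B\times\F_q^2$.

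\emph{Step 4. Matching the two tilings.}
Write $M=B\times\F_q^2\times M'$ and $T=M\times M'$. On $T$ define
\[
K_0=K\otimes1_\ell\otimes\delta_0\otimes1,\qquad
K_1=K\otimes\omega\otimes\delta_0\otimes1 .
\]
Their transforms are $\hat K\otimes1_\ell\otimes1\otimes\delta_0$ and
$\hat K\otimes\omega\otimes1\otimes\delta_0$. A \emph{block of kind} $i$ is
a pair $(g,i)$ with $g\in GL(T)$, and it represents $K_i\circ g^{-1}$.

Consider multisets of blocks with exactly one block of kind $0$. Call one a
\emph{support tiling} if translates of its supports partition $T$, and a
\emph{spectral tiling} if its spectra partition the dual. Multiplying the
tiles of Step 3 by $M'$ gives a support tiling $\mathcal P$ and a spectral
tiling $\mathcal F$. Since $|P|=|P^*|$, all tilings of either sort have the
same number of blocks of kind $1$.

In the free $\Lambda$-module on the blocks, let $\mathcal D$ be the span of
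the differences of support tilings. It is invariant under $GL(T)$, so
\[
\Gamma=\{g:(g,1)-(1,1)\in\mathcal D\}
\]
is a subgroup. We claim that $\Gamma=GL(T)$. Let $P_1$ be the support of
$K_1$, and let $T_1=B\times\F_q^2\times0\times M'$. Every map fixing $T_1$
pointwise lies in $\Gamma$. By the end of Step 3, some support tiling
contains $(1,1)$ twice, placed on $P_1$ and $P_1+t$ with $t\notin T_1$. For
a transvection $g(x)=x+\phi(x)t$, the sets $gP_1$ and $gP_1+t$ partition
the same union. So $2((g,1)-(1,1))\in\mathcal D$, and $g\in\Gamma$.
Conjugating by the maps fixing $T_1$ gives all transvections with centre
outside $T_1$. Conjugating by these gives all transvections, and the claim
follows.

The differences $g\mathcal P-\mathcal P$ now show that all blocks of kind
$0$ are also congruent modulo $\mathcal D$. Hence
$\mathcal F-\mathcal P\in\mathcal D$. So for some $e$,
\[
2^e\mathcal F=\sum_rc_r\mathcal P_r,\qquad c_r\in\Z,\quad\sum_rc_r=2^e,
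\]
where the $\mathcal P_r$ are support tilings. The multiset
$\mathcal O=\sum_gg\mathcal F$ equals $\sum_gg\mathcal P_r$ for every $r$.
For large $k$ write $2^k=2^eu+|GL(T)|v$ with $0\le u<|GL(T)|$. Then $v$ is
large, and the multiset
\[
2^eu\mathcal F+v\mathcal O=\sum_ruc_r\mathcal P_r+v\mathcal O
\]
is a sum of $2^k$ spectral tilings. It is also a sum of $2^k$ support
tilings, since $v\mathcal O$ absorbs the negative terms. Index both
decompositions by $\F_2^k$, and translate each block to its place in its
support tiling.
\end{proof}

\section{A construction of $(m,n,m,m/n)$ RDS in abelian groups}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $U,\mathcal B_0,\mathcal B_1$ from Lemma~\ref{bands}, take $E,S,S'$
from Proposition~\ref{data}, and take $T$, $k$ and the $W_\alpha$ from
Proposition~\ref{tiling}. Put
\[
G_1=U\times E\times T,\qquad G=\F_2^k\times G_1^k .
\]
Regard $W_\alpha$ as an $\cR$-valued function on $G_1$. Write
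$W_\alpha=W_\alpha^0+W_\alpha^1$, where $W_\alpha^j$ is its component on
the characters in $\mathcal B_j$. By Lemma~\ref{bands}, $W^j_\alpha(u,e,t)$
lies in $N$ if $t$ is in the support of $W_\alpha$, and is $0$ otherwise.

Let $\chi$ be a non-principal character of $N$, and let $(\psi,\psi',y)$ be
a character of $G_1$. Since $\hat W_\alpha$ takes values in $S'\cup\{0\}$,
\begin{equation}\label{piece}
\big|(\chi,\psi,\psi',y)(W_\alpha^j)\big|^2=
\begin{cases}
2|G_1|,&\text{if }\psi\in\mathcal B_j\text{ and }\hat W_\alpha(y)\ne0,\\
0,&\text{otherwise.}
\end{cases}
\end{equation}

A \emph{path} is a sequence $(\alpha_1,\dots,\alpha_k)$ with
$\mathbf j(\alpha_{r+1})=\mathbf i(\alpha_r)$ for $1\le r<k$. For each path
write $\mathbf j(\alpha_1)=(j_1,\dots,j_k)$, and define $F:G\to\cR$ by
\[
F(z,g_1,\dots,g_k)=
\sum_{\substack{\text{paths with}\\ \mathbf i(\alpha_k)=z}}\
\prod_{r=1}^kW_{\alpha_r}^{j_r}(g_r).
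\]
At a given point of $G$, exactly one path contributes. Indeed, $z$ and the
$T$-coordinate of $g_k$ determine $\alpha_k$. Then $\mathbf j(\alpha_k)$
and the $T$-coordinate of $g_{k-1}$ determine $\alpha_{k-1}$, and so on.
Hence $F$ takes values in $N$.

Now apply $\chi$ and a character of $G$ whose restriction to the $r$th copy
of $G_1$ is $(\psi_r,\psi_r',y_r)$. By \eqref{piece}, again exactly one
path contributes. The conditions $\psi_r\in\mathcal B_{j_r}$ determine
$\mathbf j(\alpha_1)$. This label and $y_1$ determine $\alpha_1$. Then
$\mathbf i(\alpha_1)$ and $y_2$ determine $\alpha_2$, and so on. The
character sum therefore has squared modulus $(2|G_1|)^k=|G|$. By
Proposition~\ref{char}, the graph of $F$ is a $(|G|,n,|G|,|G|/n)$ RDS in
$G\times N$ relative to $N$.
\end{proof}

\section{Conclusion}

We have shown that abelian semi-regular relative difference sets exist
whose forbidden subgroups have orders with arbitrarily many distinct prime
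divisors. In particular, the prime power theorem for abelian $(n,n,n,1)$
RDS does not extend to abelian $(m,n,m,m/n)$ RDS.

The groups constructed are extremely large, and we have made no attempt to
bound $m$ in terms of $n$. The method needs $n$ to be odd, and
Lemma~\ref{seed} needs $2$ to have odd order modulo $n$. The smallest
non-prime-power value covered is $n=161$. We do not know whether there is
an abelian semi-regular RDS with $n=6$ or $n=15$.

\end{document}
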